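\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]

\allowdisplaybreaks
\numberwithin{equation}{section}

\def\bbZ{{\mathbb Z}}
\def\bbE{{\bf E}}
\def\bbP{{\bf P}}
\def\TT{{\mathbb T_d}}
\def\GG{{\mathcal G}}
\def\VV{{\mathcal V}}
\def\RR{{\mathcal R}}
\def\CC{{\mathcal C}}
\def\LL{{\mathcal L}}
\def\Ext{{\mathcal T}}
\def\rt{{\bf 0}}
\def\I{{\bf 1}}
\def\eps{\varepsilon}
\def\qed{\hfill $\square$}
\DeclareMathOperator{\tr}{tr}
\newcommand{\FM}[3]{\ensuremath{\mbox{\rm FM}(#1,#2,#3)}}

\begin{document}

\title{Critical exponents for the frog model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the frog model with death at and near its critical
parameter~$p_c$. Under an explicit condition on the graph and the initial
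configuration, we prove that the transition is continuous and has the
exponents of a branching process. The mean number of visited sites
diverges like $(p_c-p)^{-1}$, and the survival probability vanishes like
$p-p_c$. The critical process visits at least $n$ sites with probability
of order $n^{-1/2}$, and is alive at time~$n$ with probability of
order~$n^{-1}$. This applies to $\bbZ^d$ in high dimensions and, at low
density, to every transitive graph whose growth dimension exceeds six. The
proof uses an operator Riccati inequality in place of the lace expansion.
\end{abstract}

\section{Introduction and results}
\label{intro}
In the frog model with death, a random number of sleeping particles, or
frogs, is placed at every site of a graph. Those at the root start out
active. At each time an active frog dies with probability $1-p$, and
otherwise jumps to a uniformly chosen neighbor, where it wakes any frogs
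that are still asleep. This paper is about what happens at and near the
value of~$p$ at which survival becomes possible.

The case $p=1$ was studied first. Telcs and Wormald~\cite{TW} proved
recurrence on~$\bbZ^d$, and Alves, Machado and Popov~\cite{shape} proved a
shape theorem; for trees see Hoffman, Johnson and Junge~\cite{HJJ}. The
study of the model with death was begun by Alves, Machado and
Popov~\cite{AMP}. Under moment conditions on the number~$\eta$ of frogs
per site, they showed that the critical parameter is nontrivial
on~$\bbZ^d$, $d\ge2$, and on the regular trees~$\TT$, $d\geq3$, and that
it tends to the Galton--Watson value $(1+\bbE\eta)^{-1}$ as $d\to\infty$.
Much of the later work concerns the location of the critical point, see
e.g.~\cite{FMS,GR,LMP}. For a variant with a fixed lifespan, Angel, de la
Riva, Hermon and Shi~\cite{ADHS} proved that the transition is sharp on
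transitive graphs and conjectured that it is continuous. M\"onch and
Klippel~\cite{MK} studied the regularity of its critical curve.

Our goal is to show that, above six dimensions, the Galton--Watson
approximation of~\cite{AMP} also gives the critical exponents, provided
that the dimension is high or the density is low. As far as we know, no
critical exponent of the frog model has been determined before on
$\bbZ^d$ for any $d\geq2$.

For Bernoulli percolation such results come from the triangle
condition~\cite{AN,BA}. On~$\bbZ^d$ it was verified by Hara and
Slade~\cite{HS} with the lace expansion, and for spread-out models by
another method in~\cite{DP,DMPS}. Recent preprints prove the triangle
condition on nonamenable transitive graphs~\cite{OA2} and the absence of
an infinite critical cluster in general~\cite{OA1}; see also~\cite{WY} and
the references there. These results do not cover the frog model. Its
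connections are oriented, their range is unbounded, and those leaving one
site are dependent and need not be positively correlated.

We now give the formal definitions. Throughout, $\GG$ is an infinite,
connected, locally finite, vertex-transitive simple graph, with vertex
set~$\VV$ and root~$\rt$. It is {\it unimodular\/} if its automorphism
group is unimodular. Cayley graphs and amenable transitive graphs have
this property~\cite[Chapter~8]{LP}. We write~$P$ for the transition matrix
of the simple random walk (SRW) on~$\GG$.

Let $\eta$ take values in $\{0,1,2,\dots\}$, with $0<\bbE\eta^2<\infty$.
Site~$x$ carries $\eta(x)$ frogs, where the $\eta(x)$ are independent
copies of~$\eta$. Each frog has its own SRW and its own number of
jumps~$\ell$, with $\bbP[\ell\geq k]=p^k$, all of these being independent.
A frog woken at time~$n$ is active at times $n,\dots,n+\ell$. As
in~\cite{AMP}, this model is denoted by \FM{\GG}{p}{\eta}. It {\it
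survives\/} if there are active frogs at all times.

Let $\RR_x$ be the set of sites that the frogs of~$x$ would visit if they
were woken. The set~$\CC$ of visited sites, in which we always
include~$\rt$, is the cluster of~$\rt$ in the oriented percolation that
joins each~$x$ to all the sites of~$\RR_x$. The model survives exactly
when~$\CC$ is infinite. Let~$\Ext$ be the last time at which some frog is
active ($\Ext=0$ if there is none), and put
\[
\theta(p)=\bbP_p[|\CC|=\infty],\qquad \chi(p)=\bbE_p|\CC|,\qquad
p_c=\inf\{p:\theta(p)>0\}.
\]
We write $f\asymp g$ if $f/g$ stays between two positive constants, which
may depend on~$\GG$ and~$\eta$. Also, $a\vee b$ and $a\wedge b$ denote the
maximum and the minimum.

\begin{defn}
The frog model on~$\GG$ with initial law~$\eta$ is\/ {\em mean-field} if
$0<p_c<1$ and
\begin{align}
\chi(p)&\asymp (p_c-p)^{-1} &&\mbox{as }p\uparrow p_c,\label{e_chi}\\
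\theta(p)&\asymp p-p_c &&\mbox{as }p\downarrow p_c,\label{e_theta}\\
\bbP_{p_c}[|\CC|\geq n]&\asymp n^{-1/2} &&\mbox{as }n\to\infty,
\label{e_vol}\\
\bbP_{p_c}[\Ext\geq n]&\asymp n^{-1} &&\mbox{as }n\to\infty.
\label{e_time}
\end{align}
\end{defn}

These are the laws of a Galton--Watson process with finite variance. They
imply that the critical model dies out and that~$\theta$ is continuous
at~$p_c$. The results below are proved in Section~\ref{proofs}.

\subsection{Mean-field behaviour}

Our criterion involves the graph only through the quantity
\[
\Theta(\GG)=\sum_{n\geq1}n^{9/4}\pi_n,\qquad\mbox{where}\quad
\pi_n=\max_y P^n(\rt,y).
\]
Note that $\Theta(\bbZ^d)$ is finite exactly when $d\geq7$.

\begin{thm}
\label{main}
There is an absolute constant $\eps_0>0$ with the following property.
If~$\GG$ is unimodular and
\begin{equation}
\label{crit}
\delta:=\Theta(\GG)\,\frac{\bbE\eta^2}{(1\vee\bbE\eta)^2}\leq\eps_0,
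\end{equation}
then the frog model on~$\GG$ with initial law~$\eta$ is mean-field.
\end{thm}

There are two natural ways to make~$\delta$ small. The first is to raise
the dimension.

\begin{thm}
\label{highd}
For every $b<\infty$ there is $d_0(b)$ such that the frog model
on~$\bbZ^d$ and on~$\TT$ is mean-field whenever $d\geq d_0(b)$ and
$\bbE\eta^2\leq b(1\vee\bbE\eta)^2$.
\end{thm}

Thus every~$\eta$ with finite variance is covered when~$d$ is large. The
single threshold $d_0(3)$ serves for the one-per-site model and for all
constant, Bernoulli, Poisson and geometric laws.

The second way is to lower the density. Here unimodularity is not needed.

\begin{thm}
\label{lowdens}
Suppose that, for some $c>0$ and all~$r$, the balls of radius~$r$ in~$\GG$
contain at least $cr^7$ sites. Then there is $\eps(\GG)>0$ such that the
frog model on~$\GG$ is mean-field whenever $\bbE\eta^2\leq\eps(\GG)$.
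\end{thm}

The hypothesis holds for $\bbZ^d$ with $d\geq7$, for all transitive graphs
of exponential growth, and for all Cayley graphs of groups of intermediate
growth. One may take, for example, one frog at each site with a small
probability~$q$, and none otherwise.

\subsection{Sharpness of the phase transition}

The proofs require the following result, in which nothing is assumed to be
small. It is the counterpart of the sharpness theorem of~\cite{ADHS} for
geometric lifetimes and initial laws that need not be Poisson.

\begin{thm}
\label{sharp}
For every transitive graph and every~$\eta$ with finite variance,
$\chi(p)<\infty$ for all $p<p_c$. If $p_c<1$, then there is $c>0$ such
that, for~$p$ close to~$p_c$,
\[
\chi(p)\geq\frac{c}{p_c-p}\quad\mbox{if }p<p_c,\qquad\quad
\theta(p)\geq c(p-p_c)\quad\mbox{if }p>p_c.
\]
\end{thm}

\subsection{Fixed lifespans and further remarks}

In the model of~\cite{ADHS}, $\eta$ is Poisson with mean~$\lambda$, and
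each frog performs a continuous-time SRW for a fixed time~$t$. As far
as~$\CC$ is concerned, this means that~$\ell$ is Poisson with mean~$t$.
Fix~$t$ and let~$\lambda_c$ be the critical density.

\begin{thm}
\label{lifespan}
Suppose that one of the following holds:
\begin{itemize}
\item $\GG=\bbZ^d$ with~$d$ larger than an absolute constant, and $t>0$ is
arbitrary;
\item $\GG$ is as in Theorem~\ref{lowdens}, and~$t$ is large enough.
\end{itemize}
Then $0<\lambda_c<\infty$, and (\ref{e_chi})--(\ref{e_vol}) hold
with~$\lambda$ in place of~$p$. In particular, the transition is
continuous.
\end{thm}

\noindent
{\it Remark.} This proves the continuity conjecture of~\cite{ADHS} only in
the cases listed. We have not computed~$\eps_0$ or~$d_0$. By analogy with
percolation, one expects mean-field behaviour at all densities above six
dimensions, and different exponents below six. Neither statement is proved
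here.

\medskip

We finish with the plan of the proof and the origin of its ingredients.
We retain each frog with probability~$s$ and follow a version~$S$ of the
two-point function as~$s$ grows. Its derivative is~$S^2$ minus an error,
which is controlled by a triangle diagram as in Aizenman and
Newman~\cite{AN}. The idea of replacing the lace expansion by such a
two-sided inequality is due to Duminil-Copin and Panis~\cite{DP}, and was
developed in~\cite{DMPS}. Those papers use random walk estimates
on~$\bbZ^d$. We regard~$S$ instead as an operator on $\ell^2(\VV)$, as
in~\cite{H19,OA2}.

The central step is Proposition~\ref{key}. As long as the error is small,
the Dirichlet form of~$S$ satisfies a Riccati inequality, and this forces
the symmetric part of~$S$ to be small outside a subspace of small trace.
That property in turn keeps the triangle diagram, and hence the error,
small. Only the symmetric part of~$S$ is needed, so the orientation of the
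model does no harm.

To pass from there to the exponents, we adapt a comparison of
Vanneuville~\cite{V}, the entropy method of Dewan and Muirhead~\cite{DM}
as used by Hutchcroft~\cite{H22}, and arguments of Kozma and
Nachmias~\cite{KN} and Sapozhnikov~\cite{Sap}.

\section{Proofs}
\label{proofs}

\subsection{Preliminaries}
\label{prelim}
To treat both models at once, in Sections~\ref{prelim}--\ref{s_sharp} we
let~$\ell$ have any law with finite mean such that $0<\bbP[\ell=0]<1$ and
\begin{equation}
\label{nbu}
\bbP[\ell\geq j+k]\leq\bbP[\ell\geq j]\,\bbP[\ell\geq k]
\qquad\mbox{for all }j,k\geq0.
\end{equation}
Geometric laws satisfy~(\ref{nbu}) with equality. Poisson laws satisfy it
too: if $j+k$ exponential waiting times add up to at most~$t$, then so do
the first~$j$ of them and the last~$k$.

Each frog of~$x$ draws one {\it arrow\/} from~$x$ (the tail) to each site
$y\neq x$ on its trajectory (the head). Frogs are {\it retained\/}
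independently with probability $s\in[0,1]$, so the original model
corresponds to $s=1$. We write $u\to v$ if $v=u$ or if~$v$ can be reached
from~$u$ along arrows of retained frogs. Put
$\tau(u,v)=\tau_s(u,v)=\bbP[u\to v]$.

A {\it kernel\/} is a function on $\VV\times\VV$ that is invariant under
automorphisms. Kernels are multiplied as matrices, $I$ is the identity,
$A^*$ is the transpose, and $A\circ B$ is the entrywise product. The
relation $A\leq B$ is meant entrywise. We write $|A|=\sum_yA(\rt,y)$, so
that $|AB|=|A||B|$ for nonnegative kernels.

Let $h(x,y)$ be the probability that a given frog of~$x$ has an arrow
to~$y$; in particular $h(x,x)=0$. Define
\[
J=(\bbE\eta)h,\qquad m=|J|,\qquad \chi_s=|\tau_s|,\qquad
S=J\tau_s,\qquad z=|S|=m\chi_s,
\]
and let $\kappa=\bbE\eta^2/(\bbE\eta)^2\geq1$. Finally, let $K(x;b,c)$ be
the mean number of ordered pairs of distinct arrows, retained or not, with
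tail~$x$ and heads~$b$ and~$c$.

\begin{lem}
\label{pairs}
We have
\[
K(x;b,c)\leq\kappa\big[J(x,b)J(x,c)+J(x,b)J(b,c)+J(x,c)J(c,b)\big].
\]
\end{lem}

\noindent
{\it Proof.} Pairs drawn by different frogs contribute
$\bbE[\eta(\eta-1)]h(x,b)h(x,c)$. By the strong Markov property
and~(\ref{nbu}), a single frog visits first~$b$ and then~$c$ with
probability at most $h(x,b)h(b,c)$. The other order is similar, and
$\bbE\eta\leq\bbE\eta^2$. \qed

\medskip

By the {\it data\/} of a site we mean the number of its frogs, their
trajectories up to death, and the list of those retained. The data of
different sites are independent. We use the van den Berg--Kesten--Reimer
(BKR) inequality~\cite{BK,R}: the probability that several events are
witnessed by the data of pairwise disjoint finite sets of sites is at most
the product of their probabilities. (It passes from finite to countable
product spaces by approximation.) A self-avoiding path of arrows is
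witnessed by the data of its sites other than the last one.

\begin{lem}
\label{tree}
We have $\tau\leq I+S$. Moreover,
\begin{align}
\bbP[b\to v,\ c\to v]&\leq\sum_w\tau(b,w)\tau(c,w)\tau(w,v),
\label{merge}\\
\bbP[u\to x,\ u\to w]&\leq\tau(u,x)\tau(x,w)+\tau(u,w)\tau(w,x)
\nonumber\\
&\qquad+\sum_{y,b,c}\tau(u,y)K(y;b,c)\tau(b,x)\tau(c,w).\label{split}
\end{align}
The first term in~(\ref{split}) can be omitted if the paths are required
to use no arrow with tail~$x$.
\end{lem}

\noindent
{\it Proof.} Take all paths to be self-avoiding. For the first claim,
split off the first arrow. For~(\ref{merge}), let~$w$ be the first site of
the path from~$c$ that lies on the path from~$b$. For~(\ref{split}),
let~$y$ be the last site of the path to~$w$ that lies on the path to~$x$.
The three terms correspond to $y=x\neq w$, to $y=w$, and to
$y\notin\{x,w\}$. In each case apply the BKR inequality. \qed

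\begin{lem}
\label{sprinkle}
Suppose that arrows are added to a model with mean cluster size~$\chi$, in
such a way that the sites remain independent and the law remains
invariant. If the mean number~$\mu$ of new arrows per site satisfies
$\mu\chi<1$, then the new mean cluster size is finite.
\end{lem}

\noindent
{\it Proof.} Split a self-avoiding path at its new arrows. By the BKR
inequality, the new mean cluster size is at most
$\sum_{k\geq0}\mu^k\chi^{k+1}$. \qed

\medskip

Now we come to the differential inequality. Put
\[
\Lambda=(S+S^2)\circ(I+S).
\]

\begin{lem}
\label{deriv}
Suppose that $\chi_{s_1}<\infty$. For $s\leq s_1$ we have
$S_s=J+\int_0^sS'_r\,dr$, where $S'\geq0$ and the kernel $Y=S^2-S'$
satisfies
\begin{equation}
\label{defect}
0\leq Y\leq3\kappa\,S(I+J)\Lambda(I+S).
\end{equation}
\end{lem}

\noindent
{\it Proof.} Call a frog {\it pivotal\/} for $u\to v$ if this connection
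holds when the frog is retained and fails when it is not. Let $\tau'(u,v)$
be the mean number of pivotal frogs.

Fix a site~$x$. Let~$A$ be the set of sites reached from~$u$ without using
the frogs of~$x$. Let~$B$ be the set of sites from which~$v$ is reached by
a path lying entirely outside~$A$. Let~$N$ be the number of arrows,
retained or not, with tail~$x$ and head in~$B$. If $v\notin A$, then a
path from~$u$ to~$v$ must leave~$A$ for the last time by one of these
arrows. So the number of pivotal frogs of~$x$ is at most
$\I_{\{x\in A\}}N$, and at least
\begin{equation}
\label{bonf}
\I_{\{x\in A\}}\I_{\{N=1\}}\geq\I_{\{x\in A\}}\big(N-N(N-1)\big).
\end{equation}
Note that $\bbP[x\in A]=\tau(u,x)$. Given~$A$, with $x\in A$, the data
of~$x$ and of the sites outside~$A$ are independent and have their
original laws. Hence, by the BKR inequality,
\[
\tau(y,v)-\sum_{w\in A}\tau(y,w)\tau(w,v)\leq\bbP[y\in B\mid A]
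\leq\tau(y,v).
\]
It follows that
\[
0\leq\tau(u,x)S(x,v)-\bbE[\I_{\{x\in A\}}N]
\leq\sum_w\bbP[x,w\in A]\,S(x,w)\tau(w,v).
\]
Similarly, by~(\ref{merge}),
\[
\bbE[\I_{\{x\in A\}}N(N-1)]\leq
\tau(u,x)\sum_{b,c,w}K(x;b,c)\tau(b,w)\tau(c,w)\tau(w,v).
\]
Bound $\bbP[x,w\in A]$ by the last two terms of~(\ref{split}), and sum
over~$x$. In view of~(\ref{bonf}), this gives
$\tau S-\tau H\tau\leq\tau'\leq\tau S$, where
\[
H(y,w)=\I_{\{y=w\}}(\tau S)(w,w)
+\sum_{b,c}K(y;b,c)\,(\tau+\tau S)(b,w)\,\tau(c,w).
\]
We have $J(\tau+\tau S)=S+S^2$ and $\tau+\tau S\leq(I+S)^2$. So
Lemma~\ref{pairs} yields
\begin{align*}
H&\leq\Lambda+\kappa\Big[(S+S^2)\circ S+J\big((I+S)^2\circ S\big)
+J\big((S+S^2)\circ\tau\big)\Big]\\
&\leq\Lambda+\kappa[\Lambda+2J\Lambda+J\Lambda]
\leq3\kappa(I+J)\Lambda.
\end{align*}
This proves~(\ref{defect}) with $S'=J\tau'$.

It remains to check that $\tau_s=I+\int_0^s\tau'_r\,dr$. If only the frogs
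of a finite set of sites are used, this is Russo's formula, applied
conditionally on the frogs and their trajectories. Let the finite set
increase to~$\VV$. The indicator that a given frog is pivotal converges.
The number of pivotal frogs of~$x$ is at most $\eta(x)$, and its mean is
at most $\tau_{s_1}(u,x)S_{s_1}(x,v)$, which is summable in~$x$. So the
formula follows by dominated convergence. \qed

\medskip

Since $|S'|\leq z^2$, the map $s\mapsto S_s$ is the integral of a bounded
function with values in the Banach algebra of absolutely summable kernels.
All derivatives below are taken in this sense, and differential
inequalities hold almost everywhere.

\subsection{The triangle bound}
\label{s_triangle}
In this section $C$ and $c$ denote positive absolute constants, which may
change from line to line. Let~$\rho$ be the norm of~$P$ as an operator on
the real space $\ell^2(\VV)$.

\begin{prop}
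\label{key}
There is an absolute constant $\eps_0>0$ with the following property.
Suppose that $1/2\leq m\leq2$ and that either
\begin{itemize}
\item[(a)] $\GG$ is unimodular and~(\ref{crit}) holds, or
\item[(b)] $\rho<1$ and $\bbE\eta^2\leq\eps_0(1-\rho)^2$.
\end{itemize}
If $\chi_{s_1}<\infty$, then $dz/ds\geq\frac34z^2$ on $[0,s_1]$.
Consequently,
\begin{equation}
\label{upper}
m\chi_s\leq\frac{4}{3(s_1-s)}\qquad\mbox{for }0\leq s<s_1.
\end{equation}
\end{prop}

Since $z\geq m\geq1/2$, it follows from~(\ref{defect}) that
\begin{equation}
\label{mass}
\frac{dz}{ds}=z^2-|Y|,\qquad |Y|\leq27\kappa|\Lambda|z^2.
\end{equation}
So we have to show that $\kappa|\Lambda|$ is small.

\medskip
\noindent
{\it Proof of Proposition~\ref{key} in case (b).} This is the familiar
argument for highly nonamenable graphs, cf.~\cite{Sch}. Since
$J\leq\bbE\eta\sum_{n\geq1}P^n$, the operator norm of~$J$ satisfies
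$\|J\|\leq\bbE\eta/(1-\rho)\leq1/2$. Counting self-avoiding paths gives
$S\leq\sum_{n\geq1}J^n$. As $J(\rt,\rt)=0$, we obtain
\[
|\Lambda|=\big((S+S^2)(I+S^*)\big)(\rt,\rt)\leq C\|J\|^2.
\]
Thus $\kappa|\Lambda|\leq C\eps_0$, which suffices. \qed

\medskip

For the rest of the section we assume~(a), and we begin with some
notation. For kernels that define bounded operators on $\ell^2(\VV)$, put
\[
\tr A=A(\rt,\rt),\qquad
\langle A,B\rangle=\tr(AB^*)=\sum_yA(\rt,y)B(\rt,y),
\]
and $\|A\|_2^2=\langle A,A\rangle$. The mass transport
principle~\cite[Section~8.2]{LP} says that a nonnegative kernel on a
unimodular graph has equal row and column sums. It follows that
$\tr(AB)=\tr(BA)$ and $\|A^*\|_2=\|A\|_2$, and that a nonnegative
kernel~$A$ has operator norm at most~$|A|$. Hence, for nonnegative
kernels, $\|AB\|_2$ is bounded both by $|A|\|B\|_2$ and by $\|A\|_2|B|$,
and the entries of~$AB$ are bounded by $\|A\|_2\|B\|_2$. This gives three
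bounds on $\langle AB,D\rangle$, whose geometric mean is
\begin{equation}
\label{holder}
\langle AB,D\rangle\leq\nu(A)\nu(B)\nu(D),\qquad\mbox{where}\quad
\nu(A)=\big(|A|\,\|A\|_2^2\big)^{1/3}.
\end{equation}

We write $(f,g)$ for the scalar product of $\ell^2(\VV)$, and~$\preceq$
for the usual order on self-adjoint operators. The {\it Laplacian\/} of a
summable kernel is
\[
\LL(A)=|A|\,I-\tfrac12(A+A^*).
\]
Given $f\in\ell^2(\VV)$, define
\[
d_f(x,y)^2=\frac12\int\big(f(\gamma x)-f(\gamma y)\big)^2\,d\gamma,
\]
where $d\gamma$ is the Haar measure on the automorphism group that gives
mass one to the stabilizer of~$\rt$. By Minkowski's inequality and
unimodularity, $d_f$ is a bounded invariant pseudometric. Moreover,
\begin{equation}
\label{form}
(f,\LL(A)f)=\frac12\sum_{x,y}A(x,y)\big(f(x)-f(y)\big)^2
=\sum_yA(\rt,y)\,d_f(\rt,y)^2.
\end{equation}
In particular, if $0\leq A\leq B$ off the diagonal, then
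$0\preceq\LL(A)\preceq\LL(B)$. When~$f$ is fixed we write
$A^\flat(x,y)=d_f(x,y)A(x,y)$. For nonnegative kernels, the triangle and
Cauchy--Schwarz inequalities give
\begin{gather}
(AB)^\flat\leq A^\flat B+AB^\flat,\qquad
|A^\flat|^2\leq|A|\,(f,\LL(A)f),\label{leib}\\
\LL(A_1A_2A_3A_4)\preceq4\sum_{i=1}^4\LL(A_i)\prod_{j\neq i}|A_j|.
\label{four}
\end{gather}

The next lemma contains everything we need to know about the frogs at
$s=0$. Put
\[
a=1\wedge\bbE\eta,\qquad\beta=a^2\Theta(\GG),\qquad L=\LL(J)/m,
\]
and observe that $\kappa\beta=\delta$.

\begin{lem}
\label{start}
There is an absolute constant $c_0>0$ such that the operator
$L_0=c_0\min\{1,(I-P)/a\}$, defined by functional calculus, satisfies
$L_0\preceq L$ and
\begin{equation}
\label{spec}
\tr\I_{[0,u]}(L_0)\leq C\beta u^{13/4}\qquad\mbox{for }0<u\leq c_0/2.
\end{equation}
Moreover, $\|J\|_2^2\leq C\beta$ and $\|J^\flat\|_2^2\leq C\beta\,(f,Lf)$
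for every~$f$.
\end{lem}

\noindent
{\it Proof.} Let $b_n=\bbE\eta\,\bbP[\ell\geq n]$ for $n\geq1$. This
sequence is nonincreasing and $\sum_nb_n\geq m\geq1/2$. A frog that jumps
draws at least one arrow, so $b_1\leq m\wedge\bbE\eta\leq2a$.

The mean number of visits to $y\neq x$ by the frogs of~$x$ is
$\sum_nb_nP^n(x,y)$. It lies between $J(x,y)$ and $gJ(x,y)$, where
$g=\sum_{n\geq0}P^n(\rt,\rt)$. Clearly $g\leq1+\Theta(\GG)<\infty$. By a
theorem of Tessera and Tointon~\cite{TT}, the escape probability of the
SRW on a transient transitive graph is bounded below by an absolute
constant, so in fact $g\leq C$. (This theorem is used only to make~$\eps_0$
independent of~$\GG$.) Hence
\[
L\succeq c\sum_{n\geq1}b_n(I-P^n).
\]
For $x\in[-1,0]$ the odd terms alone give $\sum_nb_n(1-x^n)\geq1/4$. For
$x\in[0,1]$ we use that the $b_n$ with $n>1/(8a)$ add up to at
least~$1/4$, so that
\[
\sum_nb_n(1-x^n)\geq\tfrac14\big(1-e^{-(1-x)/(8a)}\big)
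\geq c\min\{1,(1-x)/a\}.
\]
This proves that $L_0\preceq L$ for a suitable~$c_0$. In particular,
$I-P\preceq CL$.

Let $0<v\leq1/2$. There are at least $1/(4v)$ even integers~$n$ in
$[1/v,2/v]$, and each of them satisfies
$\pi_n\geq\tr P^n\geq\frac1{16}\tr\I_{[0,v]}(I-P)$. Therefore
$\tr\I_{[0,v]}(I-P)\leq C\Theta(\GG)v^{13/4}$. Taking $v=au/c_0$
gives~(\ref{spec}).

Finally, $J\leq2a\sum_{n\geq1}P^n$, and so
$\|J\|_2^2\leq4a^2\sum_nn\pi_n\leq4\beta$. By~(\ref{form}) and the
inequality $I-P^k\preceq k(I-P)$,
\[
\|J^\flat\|_2^2\leq8a^2\sum_{1\leq k\leq n}\pi_n\,(f,(I-P^k)f)
\leq8\beta\,(f,(I-P)f)\leq C\beta\,(f,Lf).
\]
\qed

\medskip

We now change the parameter from~$s$ to $t=\int_0^sz\,ds$. From here to
the end of the section, subscripts refer to~$t$ and a dot denotes the
derivative in~$t$. Only the values of~$t$ that correspond to $s\leq s_1$
are considered. Define
\[
\sigma=\frac Sz,\qquad M=\frac{\sigma+\sigma^*}2,\qquad
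X=\LL(\sigma)=I-M,
\]
and
\[
Z_t=L+\int_0^te^{-r/20}X_r\,dr.
\]
Then $X_0=L$, $0\preceq X\preceq2I$ and $0\preceq Z\preceq42I$. By
Lemma~\ref{deriv},
\begin{equation}
\label{dot}
0\leq\dot S\leq\sigma S=S\sigma,\qquad z_t\leq2e^t.
\end{equation}

Let $\varphi_t(u)$ be the solution of
$\dot\varphi=0.99\varphi-1.01\varphi^2$ with $\varphi_0=u\geq0$. It is
nonnegative and increasing in~$u$, and
$1/\varphi_t(u)\leq u^{-1}e^{-0.99t}+101/99$ for $u>0$. So we can fix an
absolute constant $t_0>0$ such that, for all $t\geq t_0$,
\begin{equation}
\label{t0}
e^{-0.98t}\leq c_0/2\qquad\mbox{and}\qquad
\varphi_t(e^{-0.98t}/2)\geq0.9.
\end{equation}
Let $\Pi_t$ be the spectral projection of~$L_0$ on $[0,e^{-0.98t}]$.
By~(\ref{spec}),
\begin{equation}
\label{trPi}
\tr\Pi_t\leq C\beta e^{-3.15t}\qquad\mbox{for }t\geq t_0.
\end{equation}
We shall prove the following statement by induction on~$k$:
\begin{equation}
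\tag{H$_k$}
z_t\geq me^{0.95t}\ \mbox{ for }t\leq k,\qquad
M_t\preceq0.1\,I+\Pi_t\ \mbox{ for }t_0\leq t\leq k.
\end{equation}
The induction step consists of the next two lemmas.

\begin{lem}
\label{diagrams}
If\/ {\rm(H$_k$)} holds, then $|\Lambda_t|\leq C\beta$ and
$\LL(\Lambda_t)\preceq C\beta Z_t$ for all $t\leq k+1$. The constant does
not depend on~$k$.
\end{lem}

\noindent
{\it Proof.} Since~$z$ is nondecreasing, $z_t\geq ce^{0.95t}$ for
$t\leq k+1$. Put $\alpha_t=0.1$ for $t\in[t_0,k]$, and $\alpha_t=1$
otherwise. Then $\int_r^t\alpha\leq0.1(t-r)+t_0+1$ for $r\leq t\leq k+1$.

For a nonnegative summable kernel~$F$ we have
$\langle F,\sigma F\rangle=\tr(F^*MF)$ and
$\langle F,F\sigma\rangle=\tr(FMF^*)$. Also
$\tr(F^*\Pi F)=\tr(\Pi FF^*\Pi)\leq|F|^2\tr\Pi$, and likewise with~$F^*$
in place of~$F$. Use (H$_k$) and~(\ref{trPi}) for $t\in[t_0,k]$, and the
bound $M\preceq I$ for the other values of~$t$. This gives
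\begin{equation}
\label{contract}
\langle F,\sigma_tF\rangle\vee\langle F,F\sigma_t\rangle
\leq\alpha_t\|F\|_2^2+C\beta e^{-3.15t}|F|^2.
\end{equation}

Fix~$f$, and put $x_t=(f,X_tf)$ and $y_t=(f,Z_tf)$. By~(\ref{leib})
and~(\ref{dot}),
\begin{equation}
\label{flatdot}
\dot S^\flat\leq S^\flat\sigma+\sigma S^\flat,\qquad
|S_t^\flat|\leq z_t\sqrt{x_t}.
\end{equation}
Let~$F$ be one of the kernels $S^2$, $S^\flat S$ and $SS^\flat$. Then,
respectively,
\[
\dot F\leq2\sigma F,\qquad \dot F\leq\sigma F+2F\sigma,\qquad
\dot F\leq2\sigma F+F\sigma.
\]
As~$F$ is nonnegative, in all three cases~(\ref{contract}) yields
\[
\frac{d}{dt}\|F\|_2^2\leq6\alpha_t\|F\|_2^2+C\beta e^{-3.15t}|F|^2.
\]
In the first case $|F_t|^2\leq Ce^{4t}$ and, by Lemma~\ref{start},
$\|F_0\|_2^2\leq C\beta$. In the other two cases
$|F_t|^2\leq Ce^{4t}x_t$ and
$\|F_0\|_2^2\leq|J^\flat|^2\|J\|_2^2\leq C\beta x_0$. Since
$e^{0.6(t-r)}e^{0.85r}\leq e^{0.9t}e^{-r/20}$ for $r\leq t$, Gronwall's
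lemma gives
\[
\|S_t^2\|_2^2\leq C\beta e^{0.9t},\qquad
\|S_t^\flat S_t\|_2^2+\|S_tS_t^\flat\|_2^2\leq C\beta e^{0.9t}y_t.
\]
Returning to~(\ref{dot}) and~(\ref{flatdot}), we find that
\begin{align*}
|\dot S_t|&\leq z_t,&
\|\dot S_t\|_2^2&\leq C\beta e^{0.9t}z_t^{-2},\\
|\dot S_t^\flat|&\leq2z_t\sqrt{x_t},&
\|\dot S_t^\flat\|_2^2&\leq C\beta e^{0.9t}z_t^{-2}y_t.
\end{align*}
Recall that $z_t\geq ce^{0.95t}$, and note that~$y_t$ is nondecreasing.
Integrating and using Lemma~\ref{start}, we get
\begin{equation}
\label{bubble}
\|S_t\|_2^2\leq C\beta,\qquad\|S_t^\flat\|_2^2\leq C\beta y_t.
\end{equation}
The same bounds show that, for $r\leq t$,
\[
\nu(\dot S_r)\leq C\beta^{1/3}e^{-r/60},\qquad
\nu(\dot S_r^\flat)\leq
C\beta^{1/3}y_t^{1/3}\big(e^{-r/20}x_r\big)^{1/6}e^{-r/120}.
\]
Therefore, by H\"older's inequality and Lemma~\ref{start},
\[
\nu(J)+\int_0^t\nu(\dot S_r)\,dr\leq C\beta^{1/3},\qquad
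\nu(J^\flat)+\int_0^t\nu(\dot S_r^\flat)\,dr\leq C\beta^{1/3}y_t^{1/2}.
\]
Expand each factor as $S_t=J+\int_0^t\dot S_r\,dr$ and
apply~(\ref{holder}) term by term. We obtain
\begin{equation}
\label{triangle}
\langle S_t^2,S_t\rangle\leq C\beta,\qquad
\langle S_t^\flat S_t+S_tS_t^\flat,S_t^\flat\rangle\leq C\beta y_t.
\end{equation}

Now $S\leq J+JS$, $J\leq S$ and $\tr J=0$, so
$\tr S\leq\tr S^2\leq\|S\|_2^2$. Consequently
\begin{align*}
|\Lambda|&\leq3\|S\|_2^2+\langle S^2,S\rangle,\\
(f,\LL(\Lambda)f)&=\|S^\flat\|_2^2+\langle(S^2)^\flat,S^\flat\rangle
\leq\|S^\flat\|_2^2+\langle S^\flat S+SS^\flat,S^\flat\rangle.
\end{align*}
Since~$f$ is arbitrary, the lemma follows from~(\ref{bubble})
and~(\ref{triangle}). \qed

\begin{lem}
\label{riccati}
If the absolute constant~$\eps_0$ is small enough, then\/ {\rm(H$_k$)}
implies\/ {\rm(H$_{k+1}$)}.
\end{lem}

\noindent
{\it Proof.} Let $t\leq k+1$. By~(\ref{defect}) and~(\ref{four}),
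\[
\LL(Y)\preceq C\kappa z^2\big(|\Lambda|X+|\Lambda|L+\LL(\Lambda)\big).
\]
Recall that $\kappa\beta=\delta\leq\eps_0$ and $L\preceq Z$. By
Lemma~\ref{diagrams} and~(\ref{mass}), we can choose~$\eps_0$,
independently of~$k$, so that
\begin{equation}
\label{small}
|Y|\leq\eps z^2,\qquad\LL(Y)\preceq\eps z^2(X+Z),\qquad
\mbox{where }\eps=10^{-5}.
\end{equation}
In particular $\dot z\geq(1-\eps)z$, which gives the first part of
(H$_{k+1}$).

For the second part, note that
$\dot\sigma=\sigma^2-Y/z^2-(\dot z/z)\sigma$, and that $\dot z/z\leq1$.
For every~$f$ we have
$(f,\sigma^2f)=(\sigma^*f,\sigma f)\leq(Mf,Mf)$, so
$\LL(\sigma^2)\succeq I-M^2=2X-X^2$. Applying the linear map~$\LL$
to~$\dot\sigma$, we get
\[
\dot X\succeq(1-\eps)X-X^2-\eps Z.
\]
To remove the last term, put $W=X-3\eps Z$. Since $\dot Z\preceq X$ and
$X\succeq0$,
\[
\dot W\succeq0.99X-X^2-\eps Z=0.99W-X^2+1.97\eps Z.
\]
Furthermore, using $Z^2\preceq42Z$,
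\[
X^2=(W+3\eps Z)^2\preceq1.01W^2+909\eps^2Z^2\preceq1.01W^2+\eps Z.
\]
We arrive at the Riccati inequality
\begin{equation}
\label{ric}
\dot W\succeq0.99W-1.01W^2,\qquad W_0=(1-3\eps)L\succeq L_0/2.
\end{equation}

The operators $U_t=\varphi_t(L_0/2)$ satisfy the corresponding equality.
They need not commute with~$W_t$, but the comparison principle still
holds. Indeed, let $D=W-U$ and $B=0.495\,I-0.505(W+U)$. Since
$2(W^2-U^2)=(W+U)D+D(W+U)$, inequality~(\ref{ric}) gives
$\dot D\succeq BD+DB$. Let~$\Phi$ be the solution of $\dot\Phi=-\Phi B$
with $\Phi_0=I$. It is invertible, and
\[
\frac{d}{dt}(\Phi D\Phi^*)=\Phi(\dot D-BD-DB)\Phi^*\succeq0.
\]
As $D_0\succeq0$, it follows that $D_t\succeq0$. So, by~(\ref{t0}), for
$t_0\leq t\leq k+1$,
\[
I-M_t=X_t\succeq W_t\succeq U_t\succeq0.9\,(I-\Pi_t).
\]
This implies the second part of (H$_{k+1}$). \qed

\medskip
\noindent
{\it Proof of Proposition~\ref{key} in case (a).} The statement (H$_0$) is
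trivial, so (H$_k$) holds for all~$k$. Hence~(\ref{small}) holds
throughout $[0,s_1]$, and $dz/ds\geq\frac34z^2$ by~(\ref{mass}).
Integrating the derivative of~$1/z$ gives~(\ref{upper}). \qed

\subsection{Sharpness}
\label{s_sharp}
In the next lemma $\GG$ is any transitive graph, and~$\theta$ is the
survival probability for $s=1$. The idea, taken from~\cite{V}, is that
conditioning the cluster to be small has less effect than removing a
proportion of order~$\theta$ of the frogs. Since~$\eta$ may be unbounded,
we express this by a supermartingale rather than by a coupling.

\begin{lem}
\label{thin}
Let $q=\bbP[\ell=0]$ and
\[
A_0=\Big(\frac12+\bbE\ell\Big)\vee
\frac{\bbE\eta^2\;\bbE\ell}{2\,\bbE[\eta q^\eta]}.
\]
Then $\chi_s<\infty$ whenever $0\leq s<1-4A_0\theta$.
\end{lem}

\noindent
{\it Proof.} A {\it state\/} $\xi=(D,W,F)$ consists of a finite set~$D$ of
opened sites, a disjoint finite set~$W$ of waiting sites, and a finite
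collection~$F$ of frogs located in~$D$. To {\it complete\/} the state, give
fresh trajectories to the frogs of~$F$, and fresh data with $s=1$ to the
sites outside~$D$. Let $\CC(\xi)$ be the union of~$D$ with the set of sites
that can be reached, along arrows with tails outside~$D$, from~$W$ or from
the trajectories of~$F$. Fix $\zeta>0$ and define
\[
V(\xi)=-\log\bbE\exp\big(-\zeta|\CC(\xi)|\big).
\]
This is finite because $q>0$, and $V(\xi)\geq\zeta|D\cup W|$. Let~$u$ be
the value of~$V$ at the initial state $(\emptyset,\{\rt\},\emptyset)$, so
that $u=-\log\bbE e^{-\zeta|\CC|}$.

Adding a site to~$W$ increases~$V$ by an amount in $[0,u]$. Indeed,
given~$\CC(\xi)$, the data outside it are fresh. So the number of
additional sites is stochastically smaller than~$|\CC|$.

Suppose that $0\leq r\leq1-A_0u$, and let the state evolve by the
following two moves.
\begin{itemize}
\item[(i)] If $F\neq\emptyset$, remove one frog from~$F$. With
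probability~$r$, sample its trajectory and add to~$W$ the sites
outside~$D$ that it visits.
\item[(ii)] Otherwise move the oldest site of~$W$, if there is one, to~$D$,
and put~$\eta_r$ frogs there. Here~$\eta_r$ is binomial with
parameters~$\eta$ and~$r$.
\end{itemize}
The set $D\cup W$ increases to a set distributed as the cluster of~$\rt$
with $s=r^2$. We claim that~$V$ is a supermartingale. Note first that,
with $r=1$, each move would preserve the mean of~$e^{-V}$.

Consider move~(i). Let~$\xi_0$ be the state obtained by just removing the
frog, and let~$\Delta$ be the increase of~$V$ when its trajectory is then
added. We have
\[
V(\xi)-V(\xi_0)=-\log\bbE e^{-\Delta}\geq\bbE[1-e^{-\Delta}]
\geq\bbE\Delta-\tfrac12\bbE\Delta^2.
\]
Write $\Delta=\sum_j\Delta_j$, where $\Delta_j\in[0,u]$ is the increase
due to the $j$-th jump, and $\Delta_j=0$ for $j>\ell$. By~(\ref{nbu}),
given the first~$j$ jumps, the mean number of further jumps is at
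most~$\bbE\ell$. Therefore $\bbE\Delta^2\leq u(1+2\bbE\ell)\bbE\Delta$.
Hence $V(\xi)\geq V(\xi_0)+r\bbE\Delta$, which is the claim for this move.

Now consider move~(ii). Let~$\xi_0$ be the state in which the site is
opened and has no frogs. Let~$g(k)$ be the increase of~$V$ when~$k$ frogs
are put there. Mark the sites of~$\GG$ independently with probability
$1-e^{-\zeta}$, so that $e^{-V(\xi)}$ is the probability that~$\CC(\xi)$
has no mark. Condition on the marks and on the completion of~$\xi_0$, and
suppose that~$\CC(\xi_0)$ has no mark. Then the new frogs lead to a mark
independently of each other, each with the same probability
$\alpha\leq1-q$. Thus
\[
\psi(k):=1-e^{-g(k)}=\bbE_*\big[1-(1-\alpha)^k\big],
\]
where $\bbE_*$ is the expectation given that $\CC(\xi_0)$ has no mark.

By Jensen's inequality, $g(k)\leq kg(1)$ and $g(1)\leq u\bbE\ell$. Since
$\psi(1)\leq1-q$, we also have $g(1)\leq\psi(1)/q$. From
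$g\leq\psi+g^2/2$ we get
\[
\bbE g(\eta_r)\leq\bbE\psi(\eta_r)
+\frac{u\,\bbE\eta^2\,\bbE\ell}{2q}\,\psi(1).
\]
On the other hand,
\[
\bbE\psi(\eta)-\bbE\psi(\eta_r)
=\bbE_*\bbE\big[(1-r\alpha)^\eta-(1-\alpha)^\eta\big]
\geq(1-r)\,\bbE[\eta q^{\eta-1}]\,\psi(1).
\]
By the choice of~$r$, these two bounds give
\[
\bbE g(\eta_r)\leq\bbE\psi(\eta)\leq-\log\bbE e^{-g(\eta)}
=V(\xi)-V(\xi_0).
\]
This proves the claim.

By monotone convergence, $\zeta\chi_{r^2}\leq u$. So $\chi_s<\infty$
whenever $0\leq s\leq1-2A_0u$. The lemma is vacuous unless
$\theta\leq1/2$. In that case $u\to-\log(1-\theta)\leq2\theta$ as
$\zeta\to0$, and the result follows. \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{sharp}.} We return to geometric lifetimes, and
write $m(p)$ and $\chi_s(p)$. Let $p_*=\sup\{p:\chi(p)<\infty\}$, so that
$p_*\leq p_c$. If $p_*=1$ there is nothing to prove, so assume that
$p_*<1$.

In the monotone coupling, raising~$p$ to~$p'$ adds on average
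\[
m(p')-m(p)\leq\bbE\eta\,\Big(\frac{p'}{1-p'}-\frac{p}{1-p}\Big)
\]
arrows per site. By Lemma~\ref{sprinkle} and the definition of~$p_*$, we
must have $(m(p_*)-m(p))\chi(p)\geq1$ for all $p<p_*$. Hence
\begin{equation}
\label{lower}
m(p_*)\geq1,\qquad\chi(p)\geq\frac{c}{p_*-p}\ \mbox{ for }p<p_*,\qquad
\chi(p_*)=\infty.
\end{equation}
In particular $p_*>0$.

For $p<p'$ and $k\geq1$ we have $p^k\leq(p/p')(p')^k$. So a frog with
parameter~$p$ is dominated by a frog with parameter~$p'$ that is retained
with probability~$p/p'$. Consequently
\begin{equation}
\label{dom}
\chi(p)\leq\chi_{p/p'}(p').
\end{equation}
For $p_*<p<1$ it follows that $\chi_{p_*/p}(p)=\infty$, and
Lemma~\ref{thin} gives $\theta(p)\geq(1-p_*/p)/(4A_0)$. The constant~$A_0$
is bounded for~$p$ near~$p_*$. So $p_c=p_*$, and all the assertions
follow. \qed

\subsection{Critical exponents}
\label{s_exp}
From now on the constants $C$ and $c$ may depend on~$\GG$ and~$\eta$.

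\medskip
\noindent
{\it Proof of Theorem~\ref{main}.} We show that the model is mean-field
under either of the hypotheses (a) and~(b) of Proposition~\ref{key}. Note
that neither of them involves~$p$.

The function $m(p)$ is continuous and increases from~$0$ to~$\infty$. If
$1/2\leq m(p)\leq2$ and $\chi(p)<\infty$, then~(\ref{upper}) with $s=0$ and
$s_1=1$ gives $m(p)\leq4/3$. So $\chi(p)=\infty$ when $m(p)=2$. By
Theorem~\ref{sharp} and~(\ref{lower}), we conclude that $0<p_c<1$ and
$1\leq m(p_c)\leq2$.

Let $p<p'<p_c$, with~$p'$ so close to~$p_c$ that $m(p')\geq1/2$.
By~(\ref{dom}) and~(\ref{upper}), $\chi(p)\leq C/(1-p/p')$. Letting
$p'\uparrow p_c$ and recalling~(\ref{lower}), we obtain~(\ref{e_chi}).

\smallskip

Next we prove the upper bounds in~(\ref{e_theta}) and~(\ref{e_vol}).
Reveal the data of the sites of~$\CC$ one at a time, until~$n$ sites have
been found or the cluster is exhausted. Let~$p$ and~$p'$ be close
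to~$p_c$. The relative entropy of the law of the data of one site
under~$\bbP_p$, with respect to its law under~$\bbP_{p'}$, is at most
$C(p-p')^2$. By the chain rule, the relative entropy of the whole
exploration is at most $C(p-p')^2\chi(p)$. This quantity bounds the
squared Hellinger distance between the two laws of the exploration, and
hence also the square of
$\bbP_{p'}[|\CC|\geq n]^{1/2}-\bbP_p[|\CC|\geq n]^{1/2}$. By Markov's
inequality,
\[
\bbP_{p'}[|\CC|\geq n]\leq\frac{2\chi(p)}{n}+C(p-p')^2\chi(p).
\]
Taking $p'=p_c$ and $p=p_c-n^{-1/2}$ gives
\begin{equation}
\label{voltail}
\bbP_{p_c}[|\CC|\geq n]\leq Cn^{-1/2},\qquad
\bbE_{p_c}[|\CC|\wedge n]\leq Cn^{1/2}.
\end{equation}
Taking $p'>p_c$ and $p=2p_c-p'$, and letting $n\to\infty$, gives
$\theta(p')\leq C(p'-p_c)$. Together with Theorem~\ref{sharp}, this
proves~(\ref{e_theta}).

\smallskip

For the lower bound in~(\ref{e_vol}), sum~(\ref{split}) over~$x$ and~$w$.
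By Lemma~\ref{pairs}, $\bbE_p|\CC|^2\leq C\chi(p)^3$ for $p<p_c$. So, for
any $b>1$,
\[
\chi(p)\leq\bbE_{p_c}[|\CC|\wedge n]+bn\,\bbP_{p_c}[|\CC|\geq n]
+\frac{C\chi(p)^3}{bn}.
\]
Take $p=p_c-\gamma n^{-1/2}$. By~(\ref{e_chi}) and~(\ref{voltail}),
\[
b\,n^{1/2}\,\bbP_{p_c}[|\CC|\geq n]\geq\frac c\gamma-C-\frac{C}{b\gamma^3}.
\]
The right-hand side is positive if we choose first~$\gamma$ small and
then~$b$ large. This proves~(\ref{e_vol}).

\smallskip

We turn to~(\ref{e_time}), and work at $p=p_c$. Let~$\CC_n$ be the set of
sites visited by time~$n$. A site of~$\CC_n$ is reached by a chain of
frogs that make at most~$n$ jumps in total. If every frog is killed before
each jump with an additional probability $1/(n+1)$, this chain remains
intact with probability at least~$1/e$. Hence
$\bbE|\CC_n|\leq e\,\chi(p_cn/(n+1))\leq Cn$. If $\Ext<n$, then
$\CC=\CC_n$. Therefore
\[
\bbP[\Ext\geq n]\geq\bbP[|\CC|\geq bn^2]-\frac{\bbE|\CC_n|}{bn^2}
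\geq\Big(\frac{c}{\sqrt b}-\frac Cb\Big)\frac1n,
\]
and a large~$b$ gives the lower bound.

For the upper bound, take a finite set $W\ni\rt$. Start the process with a
single active frog at~$\rt$, no sleeping frogs in~$W$, and the usual
configuration elsewhere. Let $\Gamma(n)$ be the supremum over~$W$ of the
probability that some frog is active at time~$n$.

If we start instead with~$k$ active frogs at sites of~$W$, this
probability is at most $k\Gamma(n)$. Indeed, take a frog that is active at
time~$n$, and trace its chain of awakenings back to one of the~$k$ initial
frogs. Erasing the other $k-1$ cannot make any site wake up earlier, so it
leaves the waking times along this chain unchanged. In particular
$\bbP[\Ext\geq n]\leq\Gamma(n)\bbE\eta$.

Let~$N$ be the sum of $\ell+1$ over all the frogs that are ever active.
For the original process, Wald's identity and~(\ref{voltail}) give
\[
\bbP[N\geq k]\leq\bbP[|\CC|\geq k]
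+\frac{\bbE\eta\,(\bbE\ell+1)\,\bbE[|\CC|\wedge k]}{k}\leq Ck^{-1/2}.
\]
Conditioning on $\eta(\rt)\geq1$ and using monotonicity, we see that the
process started from one frog satisfies $\bbP[N\geq k]\leq C_1k^{-1/2}$
for all real $k>0$, uniformly in~$W$.

Suppose that this process is alive at time~$3n$ and that $N<\gamma n^2$.
Then at some time in $[n,2n]$ the number of active frogs is positive and
at most~$\gamma n$. Such a time exists with probability at most
$\Gamma(n)$. Apply the Markov property at the first one, recalling that
lifetimes are memoryless. We get
\[
\Gamma(3n)\leq\frac{C_1}{n\sqrt\gamma}+\gamma n\,\Gamma(n)^2.
\]
Let $b=1\vee216C_1^2$ and $\gamma=1/(6b)$. Then $\Gamma(n)\leq b/n$
implies $\Gamma(3n)\leq b/(3n)$. Since $\Gamma(1)\leq b$ and~$\Gamma$ is
nonincreasing, $\Gamma(n)\leq3b/n$ for all~$n$. This
proves~(\ref{e_time}). \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{highd}.} Both graphs are Cayley graphs, so it
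is enough to show that $\Theta\to0$ as $d\to\infty$. On~$\TT$ this follows
from $\pi_n\leq\rho^n$ and $\rho=2\sqrt{d-1}/d$.

On~$\bbZ^d$ we have $\pi_n\leq1/(2d)$ for all $n\geq1$. For $d\geq7$,
divide the coordinates into seven groups of size at least $d/14$, and add
up the coordinates within each group. This maps the SRW to a symmetric
nearest-neighbor walk on~$\bbZ^7$ that takes each unit step with
probability at least $1/28$. By Fourier inversion, $\pi_n\leq Cn^{-7/2}$
with~$C$ independent of~$d$. Dominated convergence completes the proof.
\qed

\medskip
\noindent
{\it Proof of Theorem~\ref{lowdens}.} On a transitive graph whose balls
have volume at least $cr^7$, one has $\pi_n\leq Cn^{-7/2}$,
see~\cite[Section~14]{W}. So $\Theta(\GG)<\infty$. If~$\GG$ is unimodular,
hypothesis~(a) of Proposition~\ref{key} holds when $\bbE\eta^2$ is small.
Otherwise~$\GG$ is nonamenable and $\rho<1$, see~\cite[Chapters~6
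and~8]{LP}, so hypothesis~(b) holds when $\bbE\eta^2$ is small. In both
cases the proof of Theorem~\ref{main} applies. \qed

\medskip
\noindent
{\it Proof of Theorem~\ref{lifespan}.} Let $\lambda_1=2/|h|$, so that
$m=2$ at density~$\lambda_1$. For a Poisson law,
$\bbE\eta^2\leq2(1\vee\bbE\eta)^2$. Also $\lambda_1\to0$ as $t\to\infty$.
So, by the last two proofs, in either case Proposition~\ref{key} applies
at density~$\lambda_1$.

Retaining frogs with probability~$s$ now simply multiplies the density
by~$s$. Let $\lambda_*=\sup\{\lambda:\chi(\lambda)<\infty\}$.
By~(\ref{upper}), $\lambda_*\leq2\lambda_1/3$ and
$\chi(\lambda)\leq C/(\lambda_*-\lambda)$ for $\lambda<\lambda_*$. By
Lemma~\ref{sprinkle}, $\lambda_*>0$ and
$(\lambda_*-\lambda)|h|\chi(\lambda)\geq1$, so that
$\chi(\lambda_*)=\infty$. Lemma~\ref{thin} then gives
$\theta(\lambda)\geq(1-\lambda_*/\lambda)/(4A_0)$ for
$\lambda>\lambda_*$, with~$A_0$ bounded near~$\lambda_*$. Thus
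$\lambda_c=\lambda_*$, and we have~(\ref{e_chi}) and the lower bound
in~(\ref{e_theta}).

For $\lambda$ and $\lambda'$ near~$\lambda_c$, the relative entropy of the
corresponding Poisson laws is at most $C(\lambda-\lambda')^2$. With this
bound, the proofs of~(\ref{e_vol}) and of the upper bound
in~(\ref{e_theta}) given above apply with~$\lambda$ in place of~$p$. \qed

\end{document}
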